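\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\Ztwo{{\mathbb Z}/2{\mathbb Z}}
\newcommand\CP{{\mathbb{CP}}}
\newcommand\RP{{\mathbb{RP}}}
\newcommand\Mcal{{\mathcal M}}
\newcommand\Ocal{{\mathcal O}}
\DeclareMathOperator{\MacP}{MacP}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sal}{Sal}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}
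\title[Characteristic classes of matroid bundles]{Complexified oriented matroids and characteristic classes of matroid bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove MacPherson's conjecture that every characteristic class of a real vector bundle is a characteristic class of its matroid bundle. This holds in every generalised cohomology theory. In fact, each matroid bundle determines a stable real vector bundle, and $BO$ is a homotopy retract of the stable MacPhersonian.

We also construct integral Pontryagin classes of matroid bundles, and show that the integral homology of each real Grassmannian is a direct summand of that of the corresponding MacPhersonian. The proofs use a complexification, with a conjugation, that carries an action of $\CC^*$ and is functorial for all weak maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

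A {\em matroid bundle} is a family of oriented matroids of fixed rank, indexed by the cells of a complex, in which the oriented matroid of a cell specialises to those of its faces. A real vector bundle with finitely many spanning sections produces one: triangulate the base suitably and keep only the signs of the determinants of the sections. MacPherson introduced matroid bundles \cite{Mac} following his work with Gelfand on Pontryagin classes \cite{GM}. In rank $r$ they are classified by the order complex of the {\em MacPhersonian} $\MacP(r,\infty)$, the union of the posets $\MacP(r,n)$ of rank $r$ oriented matroids on $n$ elements. The passage from vector bundles to matroid bundles is induced by a map
\[ \tilde\mu: BO(r)=\Gr(r,\RR^\infty)\longrightarrow \|\MacP(r,\infty)\|. \]

MacPherson conjectured that no characteristic class is lost in this passage. The conjecture is recorded in the introduction of \cite{AD}, where Anderson and Davis establish it for the Stiefel--Whitney and Euler classes. Our first main result proves it for every cohomology theory.

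\begin{maintheorem}\label{main:all}
For every $r\geq1$, the map of suspension spectra induced by $\tilde\mu$ has a left homotopy inverse. Hence, for every generalised cohomology theory $h^*$, the map
\[ \tilde\mu^*:h^*(\|\MacP(r,\infty)\|)\longrightarrow h^*(BO(r)) \]
is a split surjection.
\end{maintheorem}

The classes of Anderson and Davis come from a spherical quasifibration attached to a matroid bundle, and spherical fibrations do not determine Pontryagin classes. The formula of Gelfand and MacPherson, revisited in detail by Abawonse and Anderson \cite{AA}, has rational coefficients and requires an auxiliary {\em fixing cycle}. In rank at most three, $\tilde\mu$ is a homotopy equivalence by work of Babson \cite{Bab} and Dobbins \cite{Dob}. A proof of that stronger statement in all ranks was published and later withdrawn \cite{Biss}. For $r\geq4$, we know of no earlier proof that even the rational class $p_1$ lies in the image of $\tilde\mu^*$.

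We deduce Theorem~\ref{main:all} by recovering the stable vector bundle itself.

\begin{maintheorem}\label{main:KO}
Every matroid bundle $\Mcal$ of rank $r$ over a finite complex $B$ has a natural class $\kappa(\Mcal)\in KO(B)$ of virtual rank $r$. This class is additive under direct sums, and $\kappa(\Mcal)=[V]$ if $\Mcal$ comes from a vector bundle $V$.

Moreover, $BO$ is a homotopy retract of the stable MacPhersonian, and the map $\pi_i(\Gr(r,\RR^n))\to\pi_i(\|\MacP(r,n)\|)$ is split injective for $1\leq i<\min(r,n-r)$.
\end{maintheorem}

In particular, $\pi_{4k}(\|\MacP(r,n)\|)$ has a summand $\ZZ$ in this range, where \cite[Theorem~D]{AD} finds a finite cyclic subquotient. Milnor showed that the stable class of a vector bundle is not determined by its underlying topological bundle \cite[Section~9]{Mil}. Thus a matroid bundle retains information that the topological bundle forgets.

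Our third result has no stable range. It applies to the {\em combinatorial Grassmannian} $\Gamma(r,N)$ of any realisable oriented matroid $N$ of rank $n$. When $N$ has exactly $n$ elements, this poset is $\MacP(r,n)$. The case of $\Ztwo$-coefficients is \cite[Theorem~B]{AD}.

\begin{maintheorem}\label{main:Z}
Let $N$ be a realised oriented matroid of rank $n$, and let $1\leq r\leq n$. The map $\tilde\mu:\Gr(r,\RR^n)\to\|\Gamma(r,N)\|$ is split injective on integral homology, and split surjective on cohomology with coefficients in any abelian group. Over $\ZZ[1/2]$, the splitting of $\tilde\mu^*$ can be chosen to be a ring homomorphism.
\end{maintheorem}

A related complexification appears in the work of Shaw and Yuen \cite{SY}. They treat the Salvetti complex \cite{Sal} with its conjugation as the complexification of an arbitrary oriented matroid, and obtain real information by comparing it with its fixed locus; see also Proudfoot \cite{Pro}. They then glue the resulting invariants over a fan, using the fact that the set of topes shrinks under degeneration to an initial matroid. We also use a complexification with a conjugation, and follow them in comparing it with its fixed locus in Proposition~\ref{prop:properties}(5). To work over the MacPhersonian, the complexification must be functorial for all weak maps, and it must admit multiplication by complex numbers.

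Let $M$ be an oriented matroid on $E$. Let $M_\RR\subset\RR^E$ be the union of the closed orthants of its topes, and define
\[ M_\CC=\{x+iy\in\CC^E : \RR x+\RR y\subset M_\RR\},\qquad \CP(M)=(M_\CC\setminus 0)/\CC^*. \]
These spaces shrink when $M$ degenerates. If $M$ is loopless, then $M_\CC$ contains the Salvetti complex, compatibly with conjugation.

\begin{maintheorem}\label{main:CP}
Let $I$ be a basis of an oriented matroid $M$ of rank $r\geq1$. The inclusion of the coordinate subspace $\CP^{r-1}=\mathbb P(\CC^I)$ into $\CP(M)$ is an equivariant homotopy equivalence for complex conjugation.
\end{maintheorem}

Every matroid bundle therefore has a complex projectivisation, and Grothendieck's construction of Chern classes \cite{Gro} applies to it. In ordinary cohomology this gives integral Pontryagin classes. In Atiyah's Real $K$-theory \cite{Ati}, which keeps track of the conjugation, it gives $\kappa$.

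The construction has several precedents. Gelfand and MacPherson already extracted Pontryagin classes from a circle bundle over a complex of rank two quotients, and such complexes were studied in \cite{Bab}. Delucchi and Falk built a model of the Salvetti complex with a discrete circle action \cite{DF}, and circle actions on Garside nerves appear in the work of Bessis \cite{Bes}. The set $M_\RR$ is the cone over Edelman's complex of acyclic sets, whose homotopy type is known \cite{Ede,ERW}. The main combinatorial input to Theorem~\ref{main:CP} is the theorem of Edelman and Walker on intervals of topes \cite{EW}.

\section{Background}

\subsection{Oriented Matroids}

Our reference is \cite{BLSWZ}. We identify sign vectors on a finite set $E$ with elements of $\{0,\pm1\}^E\subset\RR^E$, and we extend vectors on a subset of $E$ by zero. For $e\in E$, we write $e^+$ and $e^-$ for the two sign vectors with support $\{e\}$. We write $\sigma\leq\tau$ if $\tau$ agrees with $\sigma$ on $\supp\sigma$. The composition $\sigma\circ\tau$ agrees with $\sigma$ on $\supp\sigma$ and with $\tau$ elsewhere.

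An oriented matroid $M$ on $E$ is given by its set of {\em covectors}, which contains $0$ and is closed under negation and composition. The elimination axiom implies that if $f\notin\supp\sigma$ and both $\sigma+f^+$ and $\sigma+f^-$ are covectors, then so is $\sigma$. The maximal covectors are the {\em topes}. The covectors of the restriction $M|_S$ are the restrictions to $S$ of the covectors of $M$, and $M\backslash e=M|_{E\setminus e}$. The covectors of the contraction $M/D$ are the covectors of $M$ that vanish on $D$. We allow loops.

\begin{definition}
A {\em subtope} of $M$ is a sign vector $\sigma$ such that $\sigma\leq L$ for some covector $L$. For oriented matroids on $E$, we write $M'\leq M$ if every subtope of $M'$ is a subtope of $M$. In this case $M'$ is a {\em weak map image} of $M$.
\end{definition}

An element $e$ is a loop if and only if $e^+$ is not a subtope, and a coloop if and only if $e^+$ is a covector. A set $I$ is independent if and only if every sign vector supported in $I$ is a subtope. Hence, if $M'\leq M$ and the ranks agree, every basis of $M'$ is a basis of $M$.

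A subspace $V\subset\RR^E$ {\em realises} the oriented matroid $\mu(V)$ of rank $\dim V$ whose covectors are the sign vectors $\sgn x$ for $x\in V$.

\begin{example}\label{ex:U23}
The plane $x_1+x_2+x_3=0$ realises an orientation of $U_{2,3}$. Every sign vector other than $\pm(1,1,1)$ is a subtope. The subtope $(1,0,0)$ is not a covector.
\end{example}

\subsection{Salvetti Complexes and Intervals of Topes}

Suppose $M$ is loopless. The {\em Salvetti poset} has an element $w(L,T)$ for each covector $L$ and tope $T\geq L$. Its order is given by $w(L,T)\leq w(L',T')$ if $L\geq L'$ and $T=L\circ T'$. We denote its order complex by $\Sal_M$. As in \cite{SY}, the {\em conjugation} of $\Sal_M$ sends $w(L,T)$ to $w(L,L\circ(-T))$.

Let $T\neq T'$ be topes, and let $D$ be the set on which they differ. The {\em interval} $[T,T']$ consists of the topes that agree with $T$ outside $D$, ordered by inclusion of the sets on which they differ from $T$. Let $L=(T+T')/2$. If $L$ is a covector, then $w(L,T')$ belongs to the Salvetti poset, and the interval consists of all topes above $L$. The remaining intervals are homotopically trivial.

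\begin{theorem}[{\cite{EW}, \cite[Theorem~4.4.2]{BLSWZ}}]\label{thm:EW}
If $(T+T')/2$ is not a covector, then the order complex of $[T,T']\setminus\{T,T'\}$ is contractible.
\end{theorem}

\subsection{Matroid Bundles}\label{sec:bundles}

We write $\|Q\|$ for the realisation of the order complex of a poset $Q$. Let $\MacP(r,E)$ be the poset of oriented matroids of rank $r\geq1$ on $E$, and put $\MacP(r,n)=\MacP(r,\{1,\dots,n\})$. Adding a loop embeds $\MacP(r,n)$ in $\MacP(r,n+1)$, and the union is $\MacP(r,\infty)$. Adding a loop and a coloop embeds $\MacP(r,2r)$ in $\MacP(r+1,2r+2)$. The union of the spaces $\|\MacP(r,2r)\|$ is the {\em stable MacPhersonian}.

For an oriented matroid $N$ on $E$, the subposet $\Gamma(r,N)\subset\MacP(r,E)$ consists of those $M$ all of whose covectors are covectors of $N$.

\begin{definition}
A {\em matroid bundle} of rank $r$ is an order preserving map $\Mcal:Q\to\MacP(r,E)$ from a finite poset. Its {\em base} is $B=\|Q\|$.
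\end{definition}

Let $B$ be a finite simplicial complex with face poset $Q$, so that $\|Q\|$ is the barycentric subdivision of $B$. A map $g:B\to\Gr(r,\RR^E)$ is {\em tame} if $\mu\circ g$ is constant on each open simplex. These constant values define a matroid bundle $\Mcal_g$, because non-zero coordinates keep their signs under small perturbations. We say that $\Mcal_g$ {\em comes from} the vector bundle $g^*\gamma$, where $\gamma$ is the tautological bundle.

If $N=\mu(W)$, then $\Gr(r,W)$ has a semi-algebraic triangulation for which its inclusion in $\Gr(r,\RR^E)$ is tame. The resulting matroid bundle takes values in $\Gamma(r,N)$, and its realisation is the map $\tilde\mu:\Gr(r,W)\to\|\Gamma(r,N)\|$. The homotopy class of $\tilde\mu$ does not depend on the triangulation, and the maps for $W=\RR^n$ fit together to give the map in Theorem~\ref{main:all}. See \cite[Section~2.2]{AD} for these facts.

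\section{The Complexification of an Oriented Matroid}

This section proves Theorem~\ref{main:CP}. We delete one element at a time, and show that the affine chart removed at each step has no compactly supported cohomology.

\subsection{First Properties}

By definition, $M_\RR$ consists of the vectors $x\in\RR^E$ such that $\sgn x$ is a subtope. Let $S(M)$ be the set of unit vectors in $M_\RR$, and let $\RP(M)=S(M)/\pm1$.

\begin{lemma}\label{lem:basic}
Let $M$ be an oriented matroid on $E$.
\begin{enumerate}
\item The set $M_\CC$ is closed and semi-algebraic. It is stable under complex scalars, under conjugation, and under multiplication of any one coordinate by a non-negative real number.
\item We have $x+iy\in M_\CC$ if and only if $x+ty\in M_\RR$ for all $t\in\RR$.
\item The fixed locus of conjugation on $\CP(M)$ is $\RP(M)$.
\item We have $(M|_S)_\CC=M_\CC\cap\CC^S$ and $(M\oplus M')_\CC=M_\CC\times M'_\CC$.
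\item If $M'\leq M$, then $M'_\CC\subset M_\CC$. If $\mu(V)\leq M$, then $V\otimes\CC\subset M_\CC$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $M_\RR$ is closed and stable under real scalars and non-negative rescaling of coordinates. The span $\RR x+\RR y$ does not change when $x+iy$ is conjugated or multiplied by an element of $\CC^*$. Together with the Tarski--Seidenberg theorem, this gives (1). The multiples of the vectors $x+ty$ are dense in $\RR x+\RR y$, which gives (2). Part (3) follows from $M_\CC\cap\RR^E=M_\RR$. Parts (4) and (5) follow from the corresponding statements for $M_\RR$.
\end{proof}

The next proposition identifies $M_\CC$ as an enlargement of the complexification used in \cite{SY}.

\begin{proposition}
Let $M$ be loopless. The assignment $w(L,T)\mapsto L+i(T-L)$ extends affinely to a conjugation equivariant embedding $\Sal_M\to M_\CC\cap(\CC^*)^E$.
\end{proposition}

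\begin{proof}
Equivariance is clear on vertices. A simplex has vertices $w(L_j,L_j\circ T)$ with $L_0>\dots>L_k$ and $T\geq L_k$. The point with barycentric coordinates $a_0,\dots,a_k>0$ is sent to the vector $x+iy$ given by
\[ x_e=s_e(L_0)_e,\qquad y_e=(1-s_e)T_e,\qquad s_e=\sum_{j:\,(L_j)_e\neq0}a_j. \]
No coordinate of this vector vanishes. For all but finitely many $t$, the sign vector of $x+ty$ is $\pm T$ or $L_j\circ(\pm T)$ for some $j$, and so it is a tope. Since $M_\RR$ is closed, we get $x+iy\in M_\CC$. Finally, $x=\sum a_jL_j$ determines the $L_j$ and the $a_j$, and then $T=L_k\circ\sgn y$. Hence the map is injective.
\end{proof}

\begin{example}\label{ex:complexU23}
For the oriented matroid of Example~\ref{ex:U23}, a point $z\in\CC^3$ lies in $M_\CC$ if and only if $0$ lies in the convex hull of $z_1,z_2,z_3$. The points with $z_3=1$ and $|z_1|=|z_2|=1$ form two closed triangles in a torus, glued at their three vertices. This space $\Theta$ is the closed coamoeba of a line.
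\end{example}

\subsection{Real Charts}

Let $\sigma$ be a subtope. Its {\em link} $\Lk_M(\sigma)$ is the simplicial complex whose faces are the sign vectors $\tau$, with support disjoint from that of $\sigma$, such that $\sigma+\tau$ is a subtope. If $e$ is not a loop, then $\{x\in M_\RR:x_e=1\}$ is the infinite cone over $\Lk_M(e^+)$. Complexes of this kind are studied in \cite{Ede,ERW}. We give a direct proof of the fact we need.

\begin{lemma}\label{lem:link}
If a subtope $\sigma$ is not a covector, then $\Lk_M(\sigma)$ is contractible.
\end{lemma}

\begin{proof}
We use induction on $|E\setminus\supp\sigma|$. This number is positive, since a subtope of full support is a covector. Choose $f\notin\supp\sigma$, and put $\sigma^\pm=\sigma+f^\pm$ and $K=\Lk_{M\backslash f}(\sigma)$. The complex $\Lk_M(\sigma)$ is obtained from $K$ by attaching a cone over the subcomplex $\Lk_M(\sigma^\epsilon)$ for each sign $\epsilon$ such that $\sigma^\epsilon$ is a subtope. When $\sigma^\epsilon$ is not a covector, the base of this cone is contractible by induction, so attaching it does not change the homotopy type.

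If neither $\sigma^+$ nor $\sigma^-$ is a covector, then $\sigma$ is not a covector of $M\backslash f$. Thus $K$ is contractible by induction, and we are done.

Otherwise, by elimination, exactly one of them is a covector, say $\sigma^+$. If $\tau\in K$ and $L\geq\sigma+\tau$ is a covector of $M$, then $\sigma^+\circ L\geq\sigma^++\tau$. Hence $\Lk_M(\sigma^+)=K$. The first cone therefore produces a contractible complex, and the second cone, if present, keeps it contractible.
\end{proof}

\subsection{Complex Charts}

Call a locally compact semi-algebraic set $X$ {\em negligible} if $H_c^*(X;\ZZ)=0$. We use three standard facts.
\begin{itemize}
\item If a closed subset of $X$ and its complement are negligible, then so is $X$.
\item A product is negligible if one of its factors is.
\item The infinite cone over a compact polyhedron $\Lambda$ has $H^k_c\cong\tilde H^{k-1}(\Lambda)$. It is therefore negligible if and only if $\Lambda$ is non-empty and acyclic.
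\end{itemize}
Suppose we partition $X$ according to the sign vector of a semi-algebraic continuous map to $\RR^E$. If all the pieces are negligible, then so is $X$. This follows from the first fact by adding the pieces in order of increasing support.

The next lemma says that only pieces indexed by the Salvetti posets of the restrictions of $M$ can contribute to compactly supported cohomology.

\begin{lemma}\label{lem:paths}
Let $\sigma$ and $\tau$ be sign vectors with disjoint supports. Put $D=\supp\sigma$ and $S=D\cup\supp\tau$. If $\tau$ is not a covector of $M|_S$, then
\[ G(\sigma,\tau)=\{x\in\RR^D:\tau+x+t\sigma\in M_\RR\text{ for all }t\in\RR\} \]
is negligible.
\end{lemma}

\begin{proof}
We may assume that $G(\sigma,\tau)$ is non-empty. Taking $|t|$ large shows that $T_-=\tau-\sigma$ and $T_+=\tau+\sigma$ are subtopes with support $S$. Hence $M|_S$ is loopless and has $T_\pm$ as topes. In particular $D\neq\emptyset$, since $\tau$ is not a covector of $M|_S$.

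After reorientation, $\sigma$ is the indicator vector ${\bf 1}_D$. Identify the interval $[T_-,T_+]$ with the poset of subsets $A\subset D$ such that $T_-+2\cdot{\bf 1}_A$ is a tope of $M|_S$. Every $x\in\RR^D$ has a unique expression
\[ x=a{\bf 1}_D+\sum_{j=1}^k a_j{\bf 1}_{A_j},\qquad a\in\RR,\quad a_j>0,\quad \emptyset\subsetneq A_1\subsetneq\dots\subsetneq A_k\subsetneq D. \]
For generic $t$, the sets on which $x+t\sigma$ is positive are exactly $\emptyset,A_1,\dots,A_k,D$. As $M_\RR$ is closed, $x$ lies in $G(\sigma,\tau)$ if and only if every $A_j$ lies in $[T_-,T_+]$.

It follows that $G(\sigma,\tau)$ is homeomorphic to the product of $\RR$ with the infinite cone over the order complex of $[T_-,T_+]\setminus\{T_-,T_+\}$. Since $(T_-+T_+)/2=\tau$, this complex is contractible by Theorem~\ref{thm:EW}.
\end{proof}

\begin{proposition}\label{prop:chart}
If $e$ is not a coloop of $M$, then $U=\{z\in M_\CC:z_e=1\}$ is negligible.
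\end{proposition}

\begin{proof}
Partition $U$ according to the sign vector $\sigma$ of the imaginary part of $z$. Fix $\sigma$ and put $D=\supp\sigma$, so that $e\notin D$. Rescaling the coordinates in $D$ identifies the corresponding piece with $\RR_{>0}^D\times F$, where
\[ F=\{x\in\RR^E:x_e=1\text{ and }x+t\sigma\in M_\RR\text{ for all }t\in\RR\}. \]
It suffices to show that $F$ is negligible. Write $x=x'+x''$ with $x'\in\RR^D$ and $x''\in\RR^{E\setminus D}$. Let $F_0\subset F$ be the closed subset on which $x''\in(M/D)_\RR$.

We first treat $F\setminus F_0$, which we partition according to $\tau=\sgn x''$. The pieces are homeomorphic to $\RR_{>0}^{\supp\tau\setminus e}\times G(\sigma,\tau)$, where $\tau_e=1$ and $\tau$ is not a subtope of $M/D$. The last condition says that no covector of $M$ vanishes on $D$ and agrees with $\tau$ on $\supp\tau$. Equivalently, $\tau$ is not a covector of $M|_{D\cup\supp\tau}$. All the pieces are negligible by Lemma~\ref{lem:paths}.

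Next we claim that
\[ F_0=\{x'\in\RR^D:x'+t\sigma\in M_\RR\text{ for all }t\}\times\{x''\in(M/D)_\RR:x''_e=1\}. \]
The left side is contained in the right side because $M_\RR$ is stable under setting coordinates to zero. Conversely, take $(x',x'')$ in the product and $t\in\RR$. There are covectors $L\geq\sgn x''$ and $L'\geq\sgn(x'+t\sigma)$ of $M$ such that $L$ vanishes on $D$. Then $L\circ L'\geq\sgn(x+t\sigma)$, which proves the claim.

The second factor is empty if $e$ is a loop of $M/D$. Otherwise it is the infinite cone over $\Lk_{M/D}(e^+)$. The vector $e^+$ is not a covector of $M$, hence not of $M/D$, so this link is contractible by Lemma~\ref{lem:link}. In both cases $F_0$ is negligible.
\end{proof}

\begin{example}
In Example~\ref{ex:complexU23}, the chart $z_3=1$ is the infinite cone over the double mapping cylinder of the coordinate projections $S^1\leftarrow\Theta\to S^1$. These projections identify $H_1(\Theta;\ZZ)$ with $\ZZ^2$, so the cylinder is acyclic.
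\end{example}

\begin{proof}[Proof of Theorem~\ref{main:CP}]
We show by induction on $|E\setminus I|$ that the three inclusions
\begin{equation}\label{eq:three}
\mathbb P(\CC^I)\subset\CP(M),\qquad \mathbb P(\RR^I)\subset\RP(M),\qquad S(\RR^I)\subset S(M)
\end{equation}
are homotopy equivalences. They are equalities if $E=I$. Otherwise choose $e\notin I$. Then $e$ is not a coloop and $I$ is a basis of $M\backslash e$. If $e$ is a loop, deleting it changes none of the spaces, so assume that it is not.

The chart $U$ of Proposition~\ref{prop:chart} is the infinite cone with apex $e^+$ over the compact semi-algebraic set
\[ \Lambda=\{v\in\CC^{E\setminus e}:|v|=1,\ v+e^+\in M_\CC\}. \]
Hence $\Lambda$ is non-empty and acyclic. The map $\Lambda\times[0,1]\to\CP(M)$ given by $(v,s)\mapsto[sv+(1-s)e^+]$ identifies $\CP(M)$ with the mapping cone of $\Lambda\to\CP(M\backslash e)$. Thus the inclusion $\CP(M\backslash e)\subset\CP(M)$ is an isomorphism on integral homology. The smaller space is simply connected by induction, and so is the larger one by van Kampen's theorem, since $\Lambda$ is connected. The inclusion is a homotopy equivalence by Whitehead's theorem.

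In the same way, $\RP(M)$ is obtained from $\RP(M\backslash e)$ by attaching a cone over $\Lk_M(e^+)$, and $S(M)$ is obtained from $S(M\backslash e)$ by attaching cones over $\Lk_M(e^+)$ and $\Lk_M(e^-)$. These links are contractible by Lemma~\ref{lem:link}. This completes the induction.

A compact semi-algebraic set with a semi-algebraic involution has an equivariant triangulation. The first inclusion in \eqref{eq:three} is a homotopy equivalence, and by Lemma~\ref{lem:basic}(3) its restriction to fixed loci is the second one. The equivariant Whitehead theorem finishes the proof.
\end{proof}

\begin{corollary}\label{cor:spheres}
Let $M$ have rank $r\geq 1$. If $M'\leq M$ has rank $r$, then $S(M')\subset S(M)$ is a homotopy equivalence. If $\dim V=r$ and $\mu(V)\leq M$, then the inclusion of the unit sphere $S(V)\subset S(M)$ is a homotopy equivalence.
\end{corollary}

\begin{proof}
For the first statement, apply \eqref{eq:three} to a basis of $M'$. For the second, let $I$ be a basis of $\mu(V)$. Scaling the coordinates outside $I$ down to zero deforms the inclusion $V\setminus0\to M_\RR\setminus0$ to the homeomorphism $V\setminus0\to\RR^I\setminus0$. Now apply \eqref{eq:three} again.
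\end{proof}

\section{Characteristic Classes of Matroid Bundles}

\subsection{Projective Bundle Formulas}

Fix a matroid bundle $\Mcal:Q\to\MacP(r,E)$ with base $B$. A closed simplex $\delta$ of $B$ corresponds to a chain in $Q$, whose least element we denote by $\min\delta$.

\begin{definition}
The {\em complex projectivisation} of $\Mcal$ is the compact space
\[ \CP(\Mcal)=\bigcup_\delta\ \delta\times\CP(\Mcal(\min\delta))\ \subset\ B\times\mathbb P(\CC^E). \]
The spaces $\RP(\Mcal)$ and $S(\Mcal)$ are defined by the same formula. Conjugation acts on $\CP(\Mcal)$ over the trivial action on $B$, with fixed locus $\RP(\Mcal)$.
\end{definition}

The tautological line bundle $\Ocal(-1)$ on $\mathbb P(\CC^E)$ has an antilinear involution covering the conjugation. We consider the following four triples, each consisting of a multiplicative cohomology theory $h^*$, a space $X$, and a class $\alpha$.
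\begin{enumerate}
\item[(i)] Integral cohomology, $X=\CP(\Mcal)$, and $\zeta=-c_1(\Ocal(-1))$.
\item[(ii)] Cohomology modulo $2$, $X=\RP(\Mcal)$, and the first Stiefel--Whitney class $\theta$ of the real tautological line bundle.
\item[(iii)] Borel equivariant cohomology modulo $2$, $X=\CP(\Mcal)$, and the equivariant Euler class $\tilde\zeta$ of $\Ocal(-1)$. The coefficient ring is $(\Ztwo)[u]$ with $\deg u=1$.
\item[(iv)] Real $K$-theory $KR^*$, $X=\CP(\Mcal)$, and $\ell=[\Ocal(-1)]\in KR^0$. On a space with trivial involution, $V\mapsto V\otimes\CC$ identifies $KO^*$ with $KR^*$.
\end{enumerate}
In each case, the classes $1,\alpha,\dots,\alpha^{r-1}$ form a basis over $h^*(\mathrm{pt})$ for the cohomology of the standard projective space of dimension $r-1$. In case (iv), this follows by induction on $r$ from the Thom isomorphism of \cite[Section~2]{Ati}. By Mayer--Vietoris, the same classes form a basis over the base for the projectivisation of a real vector bundle, or of its complexification. The next lemma extends this to our families, which need not be locally trivial.

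\begin{lemma}\label{lem:LH}
Let $B$ be a finite simplicial complex and let $F$ be a compact semi-algebraic set with a semi-algebraic involution. Let $F_\delta\subset F$ be closed invariant semi-algebraic subsets, indexed by the simplices of $B$, such that $F_\delta\subset F_{\delta'}$ whenever $\delta'\subset\delta$. Let $h^*$ be one of the theories above. If homogeneous classes $\alpha_1,\dots,\alpha_r\in h^*(F)$ restrict to an $h^*(\mathrm{pt})$-basis of every $h^*(F_\delta)$, then they form an $h^*(B)$-basis for the cohomology of $X=\bigcup_\delta\delta\times F_\delta$.
\end{lemma}

\begin{proof}
We use induction on the number of simplices. Remove the interior of a maximal simplex $\delta$ to obtain $B'$, and let $X'$ be the part of $X$ over $B'$. Excision gives
\[ h^*(X,X')\cong h^*(\delta\times F_\delta,\partial\delta\times F_\delta),\qquad h^*(B,B')\cong h^*(\delta,\partial\delta). \]
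By the suspension isomorphism and the hypothesis on $F_\delta$, multiplication by the $\alpha_j$ is an isomorphism $h^*(B,B')^{\oplus r}\to h^*(X,X')$. Conclude by the five lemma.
\end{proof}

\begin{proposition}\label{prop:PB}
In each of the cases {\rm(i)--(iv)}, there is a unique monic polynomial $f$ of degree $r$ over $h^*(B)$ with $f(\alpha)=0$, and $h^*(X)=h^*(B)[\alpha]/(f)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}(5) and Theorem~\ref{main:CP}, Lemma~\ref{lem:LH} applies to $1,\alpha,\dots,\alpha^{r-1}$. Express $\alpha^r$ in this basis.
\end{proof}

\begin{definition}
Write the polynomials in cases (i), (ii) and (iv) as
\begin{align*}
f_H(\zeta)&=\zeta^r+c_1\zeta^{r-1}+\dots+c_r, & c_k&\in H^{2k}(B;\ZZ),\\
f_W(\theta)&=\theta^r+w_1\theta^{r-1}+\dots+w_r, & w_k&\in H^k(B;\Ztwo),\\
f_K(\ell)&=\ell^r-\lambda_1\ell^{r-1}+\dots+(-1)^r\lambda_r, & \lambda_k&\in KO(B).
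\end{align*}
The {\em Pontryagin classes} of $\Mcal$ are $p_k(\Mcal)=(-1)^kc_{2k}$, where $c_j=0$ for $j>r$. The {\em stable class} of $\Mcal$ is $\kappa(\Mcal)=\lambda_1$.
\end{definition}

\subsection{Properties of the Classes}

\begin{proposition}\label{prop:properties}
The following statements hold for every matroid bundle.
\begin{enumerate}
\item The classes $c_k$, $w_k$ and $\kappa$ commute with pullback along order preserving maps $Q'\to Q$, and do not change when a loop is added.
\item The class $\kappa(\Mcal)$ has virtual rank $r$.
\item The polynomials $f_H$, $f_W$ and $f_K$ are multiplicative under direct sums. In particular, $\kappa$ is additive.
\item If $k$ is odd, then $2c_k=0$.
\item We have $c_k\equiv w_k^2\pmod 2$. In particular, $p_k\equiv w_{2k}^2\pmod2$.
\end{enumerate}
\end{proposition}

\begin{proof}
An order preserving map induces a map of projectivisations that preserves $\alpha$, and adding a loop does not change the projectivisation. Hence (1) follows from the uniqueness in Proposition~\ref{prop:PB}. Over a vertex we have $f_K=(\ell-1)^r$, which gives (2).

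For (3), write points of the fibres of $\CP(\Mcal'\oplus\Mcal'')$ as $[z':z'']$. Cover this space by $X'=\{|z'|\geq|z''|\}$ and $X''=\{|z'|\leq|z''|\}$. The projection $[z':z'']\mapsto[z']$ is an equivariant map $X'\to\CP(\Mcal')$ over $B$ which identifies the tautological bundles. So the polynomial of $\Mcal'$, evaluated at $\alpha$, vanishes on $X'$. Likewise that of $\Mcal''$ vanishes on $X''$. Their product lifts to cohomology relative to $X'\cup X''$, and is therefore zero. It is monic of the correct degree, so uniqueness applies. The real case is identical.

Conjugation is a homeomorphism of $\CP(\Mcal)$ over $B$ that sends $\zeta$ to $-\zeta$. Uniqueness gives $c_k=(-1)^kc_k$, which is (4).

For (5) we restrict to the fixed locus. Let $\tilde f$ be the polynomial of case (iii), and put $A=H^*(B;\Ztwo)[u]$. The equivariant cohomology of $\RP(\Mcal)$ is $A[\theta]/(f_W)$. On this locus, $\Ocal(-1)$ is the sum of two copies of the real tautological bundle, on which conjugation acts by $1$ and $-1$. So $\tilde\zeta$ restricts to $\theta(\theta+u)$, and $f_W(\theta)$ divides $\tilde f(\theta^2+\theta u)$ in $A[\theta]$. Substituting $\theta+u$ for $\theta$ shows that $f_W(\theta+u)$ divides it too.

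These two divisors are $\theta^r$ and $(\theta+u)^r$ modulo nilpotents, so they become comaximal after inverting the non-zero-divisor $u$. Comparing degrees of monic polynomials gives
\[ \tilde f(\theta^2+\theta u)=f_W(\theta)f_W(\theta+u). \]
Setting $u=0$ turns $\tilde f$ into the reduction of $f_H$. Thus $f_H(\theta^2)\equiv f_W(\theta)^2\pmod 2$.
\end{proof}

\subsection{Comparison with Vector Bundles}

\begin{proposition}\label{prop:compare}
Let $g:B\to\Gr(r,\RR^E)$ be tame and let $V=g^*\gamma$. Then
\[ c_k(\Mcal_g)=c_k(V\otimes\CC),\qquad w_k(\Mcal_g)=w_k(V),\qquad \kappa(\Mcal_g)=[V]. \]
In particular, $p_k(\Mcal_g)=p_k(V)$ in $H^{4k}(B;\ZZ)$.
\end{proposition}

\begin{proof}
A simplex $\delta$ of the barycentric subdivision is a chain $\eta_0\subset\dots\subset\eta_m$ of closed simplices of $B$, and $\min\delta=\eta_0$. Consider
\[ Y=\bigcup_\delta\ \delta\times\min\delta\ \subset\ B\times B \]
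with its projections $q_1,q_2:Y\to B$. Each $\min\delta$ is contractible, so $q_1^*$ is an isomorphism in all four theories by Lemma~\ref{lem:LH}. Both coordinates of a point of $\delta\times\min\delta$ lie in $\eta_m$, so $q_1$ and $q_2$ are homotopic along line segments.

If $(b,b')\in\delta\times\min\delta$, then $\mu(g(b'))\leq\Mcal_g(\min\delta)$. By Lemma~\ref{lem:basic}(5), the formula $(b,b',[z])\mapsto(b,[z])$ defines an equivariant map
\begin{equation}\label{eq:compare}
\mathbb P(q_2^*V\otimes\CC)\longrightarrow\CP(\Mcal_g)
\end{equation}
which covers $q_1$ and preserves the tautological bundle. It restricts to a map $\mathbb P(q_2^*V)\to\RP(\Mcal_g)$.

Consequently $q_1^*f_H$, $q_1^*f_W$ and $q_1^*f_K$ are the unique monic relations of degree $r$ on these ordinary projective bundles. The coefficients of the first two relations are $q_2^*c_k(V\otimes\CC)$ and $q_2^*w_k(V)$. The third relation is $\sum_k(-1)^kq_2^*[\Lambda^kV]\,\ell^{r-k}=0$. Indeed, $q_2^*V\otimes\Ocal(1)$ has a nowhere vanishing equivariant section, whose Koszul complex is exact. Since $q_1^*=q_2^*$ is injective, the proposition follows.
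\end{proof}

We obtain a local formula for the integral Pontryagin classes whose only input is a chain of oriented matroids.

\begin{corollary}
For all $r,n,k$, there is an integer valued function $P$ on the chains $M_0\leq\dots\leq M_{4k}$ of $\MacP(r,n)$ with the following property. For every tame map $g:B\to\Gr(r,\RR^n)$, the cochain
\[ (\eta_0\subset\dots\subset\eta_{4k})\longmapsto P(\Mcal_g(\eta_0),\dots,\Mcal_g(\eta_{4k})) \]
on the barycentric subdivision of $B$ is a cocycle representing $p_k(g^*\gamma)\in H^{4k}(B;\ZZ)$.
\end{corollary}

\begin{proof}
Regard the identity map of $\MacP(r,n)$ as a matroid bundle. Let $P$ be a simplicial cocycle representing its class $p_k$, extended by zero to chains with repetitions. Apply Propositions~\ref{prop:properties}(1) and~\ref{prop:compare}.
\end{proof}

\section{Proofs of Theorems \ref{main:all} and \ref{main:KO}}

Let $k_{r,n}:\|\MacP(r,n)\|\to BO$ classify the class $\kappa-r$ of the identity matroid bundle. Let $j_{r,n}:\Gr(r,\RR^n)\to BO$ be the standard map, which classifies $[\gamma]-r$. Proposition~\ref{prop:compare} gives a homotopy
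\begin{equation}\label{eq:factor}
k_{r,n}\circ\tilde\mu\simeq j_{r,n}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main:KO}]
The statements about $\kappa$ are contained in Propositions~\ref{prop:properties} and~\ref{prop:compare}. The map $j_{r,n}$ is an isomorphism on $\pi_i$ for $i<\min(r,n-r)$, so \eqref{eq:factor} gives the statement about homotopy groups.

Let $\MacP_\infty$ be the stable MacPhersonian, and write $BO=\bigcup_r\Gr(r,\RR^{2r})$. The maps $\tilde\mu$ commute with stabilisation up to homotopy, as their homotopy classes do not depend on the triangulation. So do the maps $k_{r,2r}$, by parts (1)--(3) of Proposition~\ref{prop:properties}. By the homotopy extension property, they assemble to maps $BO\to\MacP_\infty\to BO$. By \eqref{eq:factor}, the composite is homotopic to the inclusion on each $\Gr(r,\RR^{2r})$. It therefore induces isomorphisms on all homotopy groups and is a homotopy equivalence.
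\end{proof}

To return to a fixed rank, we use the stable splitting of Mitchell and Priddy.

\begin{theorem}[{\cite{MP}; see also \cite{Sch}}]\label{thm:MP}
For every $m\geq1$, the standard map $\Sigma^\infty BO(m)_+\to\Sigma^\infty BO(m+1)_+$ has a left homotopy inverse.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main:all}]
Composing the retractions of Theorem~\ref{thm:MP} gives compatible maps $\Sigma^\infty BO(m)_+\to\Sigma^\infty BO(r)_+$ for all $m\geq r$. They assemble to a map $s:\Sigma^\infty BO_+\to\Sigma^\infty BO(r)_+$, which is left inverse to the map induced by the inclusion $j:BO(r)\to BO$.

By Proposition~\ref{prop:properties}(1), the maps $k_{r,n}$ assemble to a map $k:\|\MacP(r,\infty)\|\to BO$. By \eqref{eq:factor}, the maps $k\circ\tilde\mu$ and $j$ are homotopic on each finite Grassmannian, so they agree on integral homology. Hence
\[ \phi=s\circ\Sigma^\infty k_+\circ\Sigma^\infty\tilde\mu_+ \]
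induces the identity on the integral homology of the connective spectrum $\Sigma^\infty BO(r)_+$. Thus $\phi$ is an equivalence, and $\phi^{-1}\circ s\circ\Sigma^\infty k_+$ is the required left inverse.
\end{proof}

\section{Integral Cohomology of Finite Grassmannians}

Throughout this section, $W\subset\RR^E$ has dimension $n$ and $N=\mu(W)$. We put
\[ G=\Gr(r,W),\qquad a=\lfloor r/2\rfloor,\qquad b=\lfloor(n-r)/2\rfloor. \]
Let $\Mcal$ be the matroid bundle given by the inclusion $\Gamma(r,N)\subset\MacP(r,E)$. By Proposition~\ref{prop:compare}, the Pontryagin and Stiefel--Whitney classes of $\gamma$ lie in the image of $\tilde\mu^*$. When $r$ and $n-r$ are both odd, one further class is needed.

\subsection{A Class of Odd Degree}

We recall the Becker--Gottlieb transfer \cite{BG75,BG76}. Let $\pi:X\to B$ be a fibration over a finite complex whose fibres have the homotopy type of a finite complex. Then there is a homomorphism $\tr:H^*(X;\ZZ)\to H^*(B;\ZZ)$, natural for maps of fibrations that are homotopy equivalences on fibres. For a smooth bundle with closed fibres, we have $\tr(y)=\pi_!(y\cdot e(T_\pi))$. Here $e(T_\pi)$ is the Euler class of the vertical tangent bundle, with coefficients in its orientation system.

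Assume that $r$ and $n-r$ are odd. Then $G$ is orientable, of dimension $4ab+n-1$. Let $\iota:S(\gamma)\to S(W)$ be the map $(V,v)\mapsto v$, let $\omega$ generate $H^{n-1}(S(W);\ZZ)$, and put
\[ \rho=\tr(\iota^*\omega)\in H^{n-1}(G;\ZZ). \]

\begin{lemma}\label{lem:rho}
The class $\rho$ lies in the image of $\tilde\mu^*$, and $\int_G\rho\cdot p_a(\gamma)^b=\pm1$.
\end{lemma}

\begin{proof}
The space $S(\Mcal)$ is the homotopy colimit of the diagram $M\mapsto S(M)$ over $\Gamma(r,N)$. The maps in this diagram are homotopy equivalences by Corollary~\ref{cor:spheres}. The projection of such a homotopy colimit to $\|\Gamma(r,N)\|$ is a quasifibration \cite[Section~1]{Qui}. The associated fibration therefore has fibre homotopy equivalent to $S^{r-1}$, and it has a transfer.

Each $M\in\Gamma(r,N)$ satisfies $M\leq N$, so the second projection maps $S(\Mcal)$ to $S(N)$. By Corollary~\ref{cor:spheres}, the class $\omega$ extends to $S(N)$. Let $\rho(\Mcal)$ be the transfer of its pullback to $S(\Mcal)$.

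Take $Y$ as in the proof of Proposition~\ref{prop:compare}, with $B=G$. As in \eqref{eq:compare}, the formula $(b,b',v)\mapsto(\tilde\mu(b),v)$ defines a map $q_2^*S(\gamma)\to S(\Mcal)$ covering $\tilde\mu\circ q_1$. It commutes with the maps to $S(N)$, and it is a homotopy equivalence on fibres by Corollary~\ref{cor:spheres}. Naturality of the transfer gives $q_1^*\tilde\mu^*\rho(\Mcal)=q_2^*\rho$. Hence $\tilde\mu^*\rho(\Mcal)=\rho$.

It remains to compute the integral. Write $\pi:S(\gamma)\to G$ for the projection. The map $\iota$ is a smooth bundle with fibre $G'=\Gr(2a,\RR^{2a+2b+1})$. On this fibre, $T_\pi$ is the tautological bundle $\gamma'$ and $\pi^*\gamma$ is $\gamma'\oplus\RR$. Since $p_a(\gamma')=e(\gamma')^2$ modulo torsion, we have
\[ \int_G\rho\cdot p_a(\gamma)^b=\pm\int_{S(\gamma)}\iota^*\omega\cdot e(T_\pi)\cdot\pi^*p_a(\gamma)^b=\pm\int_{G'}e(\gamma')^{2b+1}. \]
The last integral is the Euler number of $(\gamma')^{\oplus(2b+1)}$. The orthogonal projections of $2b+1$ independent vectors define a section of this bundle with exactly one zero, which is transverse. So the Euler number is $\pm1$.
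\end{proof}

\subsection{Proof of Theorem~\ref{main:Z}}

We use two classical facts about $G$, see \cite{Ehr,CK}. First, the torsion in its integral homology and cohomology is annihilated by $2$. Second, its total rational Betti number is $2\binom{a+b}{a}$ if $r$ and $n-r$ are both odd, and $\binom{a+b}{a}$ otherwise.

Let $\overline H$ be $H^*(G;\ZZ)$ modulo torsion. Let $R$ be the quotient of $\ZZ[y_1,\dots,y_a,\bar y_1,\dots,\bar y_b]$, with $\deg y_k=\deg\bar y_k=4k$, by the homogeneous components of the relation
\[ (1+y_1+\dots+y_a)(1+\bar y_1+\dots+\bar y_b)=1. \]
Up to regrading, $R$ is the integral cohomology ring of $\Gr(a,\CC^{a+b})$. Thus it is free of rank $\binom{a+b}{a}$, its top degree is generated by $y_a^b$, and its Poincar\'e pairing is unimodular. Sending $y_k$ to $p_k(\gamma)$ and $\bar y_k$ to $p_k(\gamma^\perp)$ defines a ring homomorphism $\varphi:R\to\overline H$. The structure of $\overline H$ is well known. We include a proof in order to identify $\rho$ as a generator.

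\begin{lemma}\label{lem:generators}
If $r$ and $n-r$ are both odd, then $(y,y')\mapsto\varphi(y)+\varphi(y')\rho$ is an isomorphism $R\oplus R\to\overline H$. Otherwise $\varphi$ is an isomorphism.
\end{lemma}

\begin{proof}
A homomorphism between lattices of equal rank is an isomorphism if it pulls back some integral bilinear form to a unimodular one. This follows by taking determinants. For $n$ even, we apply it to the intersection form of $G$.

If $r$ and $n-r$ are even, then $\int_Gp_a(\gamma)^b$ is the Euler number of $\gamma^{\oplus2b}$, which is $\pm1$ as in Lemma~\ref{lem:rho}. So the intersection form pulls back to the Poincar\'e pairing of $R$, up to sign.

If both are odd, then $G$ has odd dimension, and the form on $R\oplus R$ vanishes on each summand. By Lemma~\ref{lem:rho}, it pairs the two summands by the Poincar\'e pairing, up to sign. It is again unimodular.

If $n$ is odd, then $G$ contains $\Gr(2a,\RR^{2a+2b})$, on which $\gamma$ is stably isomorphic to the tautological bundle. By the first case, restriction gives a left inverse to $\varphi$. A split injection between lattices of equal rank is an isomorphism.
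\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:Z}]
The Stiefel--Whitney classes of $\gamma$ generate $H^*(G;\Ztwo)$, so $\tilde\mu^*$ is surjective modulo $2$. Every torsion class in $H^*(G;\ZZ)$ is annihilated by $2$, so it is the integral Bockstein of a class modulo $2$. It therefore lies in the image of $\tilde\mu^*$. Together with Lemmas~\ref{lem:rho} and~\ref{lem:generators}, this shows that $\tilde\mu^*$ is surjective over $\ZZ$.

The group $A=H_k(G;\ZZ)$ is a finite direct sum of copies of $\ZZ$ and $\Ztwo$. Hence $\tilde\mu^*$ is also surjective with coefficients in $A$. Choose a class in $H^k(G;A)$ that evaluates to the identity of $A$, and lift it to $\|\Gamma(r,N)\|$. Evaluation of the lift is a left inverse to $\tilde\mu_*$ on $H_k$.

As the chain groups are free, these left inverses are induced by a chain map $C_*(\|\Gamma(r,N)\|)\to C_*(G)$. Its composite with $\tilde\mu_*$ is a quasi-isomorphism of free complexes, hence a chain homotopy equivalence. This gives the splitting for all coefficient groups.

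Finally, we work over $\ZZ[1/2]$. The second projection maps $\CP(\Mcal)$ to $\CP(N)$, on which $\zeta^n=0$ by Theorem~\ref{main:CP}. By Proposition~\ref{prop:PB}, we can therefore write
\[ \zeta^n=f_H(\zeta)\,(\zeta^{n-r}+\bar c_1\zeta^{n-r-1}+\dots+\bar c_{n-r}) \]
as polynomials, with $\bar c_k$ of degree $2k$. The classes $c_k$ with $k$ odd vanish by Proposition~\ref{prop:properties}(4), and hence so do the classes $\bar c_k$ with $k$ odd. It follows that $y_k\mapsto(-1)^kc_{2k}$ and $\bar y_k\mapsto(-1)^k\bar c_{2k}$ define a ring homomorphism
\[ R[1/2]\longrightarrow H^*(\|\Gamma(r,N)\|;\ZZ[1/2]). \]
Its composite with $\tilde\mu^*$ is $\varphi$, since the $y_k$ generate $R$. If $r$ and $n-r$ are odd, extend it by $\rho\mapsto\rho(\Mcal)$. This is multiplicative, because both classes have odd degree and so square to zero. By Lemma~\ref{lem:generators}, we obtain a ring homomorphism that is a section of $\tilde\mu^*$.
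\end{proof}

\begin{remark}
The results above determine the image of $\tilde\mu^*$ and make no assertion about its kernel. We also do not claim that $\kappa(\Mcal)$ is represented by a vector bundle of rank $r$ when the base has dimension greater than $r$.
\end{remark}

\end{document}
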